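\documentclass[11pt, reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\title[A local lower bound for the energy]{A local lower bound for the energy \\ at anti-de Sitter infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article studies the energy contained in a piece of the conformal boundary of an asymptotically anti-de Sitter spacetime. We consider three-dimensional initial data with scalar curvature at least $-6$, such as maximal data satisfying the weak energy condition. We prove that the energy in a disc of radius $\ell$ at infinity, taken with an explicit weight, is at least $-3/\ell$. Only a neighborhood of the disc is used: the rest of the manifold may be incomplete and may violate the energy condition. This is a quantum energy inequality in the form of a theorem on scalar curvature. It implies that the total energy bounds the mass aspect as a distribution, and likewise the quasi-local energy density of Chen, Wang and Yau on large surfaces. We also show that no such inequality holds in any higher dimension.
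\end{abstract}
\maketitle

\section{Introduction}

In \cite{CWY}, Chen, Wang and Yau defined a quasi-local energy and an energy density with respect to the anti-de Sitter (AdS) spacetime, and identified their limits at infinity. The positivity theorems of the subject concern the integral of the density over a whole closed surface. The present article asks how much of this positivity can be localized. The density itself has no sign, so the question is whether a given part of the surface can hold an arbitrarily large negative energy. We answer it at the conformal boundary: this is impossible in $3+1$ dimensions, and possible in all higher dimensions.

We first recall the relevant definitions. The cosmological constant is $-3$. Let $\Sigma$ be a spacelike 2-sphere with induced metric $\sigma$ and spacelike mean curvature vector $\vec H$. Embed $\sigma$ isometrically in a static slice $\mathbb H^3$ of the AdS spacetime, and let $H_0$ be the mean curvature of the image and $\Omega$ the static potential. The quasi-local energy of \cite{CWY} is then
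\[ \frac1{8\pi}\int_\Sigma \Omega\,(H_0-|\vec H|)\,d\sigma , \]
and its density is $(H_0-|\vec H|)/\Omega$. On the coordinate spheres of an asymptotically AdS initial data set, $r^3(H_0-|\vec H|)$ converges to the mass aspect
\[ \mu=g^{(-5)}_{rr}+\tfrac32\tr_{S^2}g^{(-1)}, \]
see \cite[Section 7.2]{CWY}. Up to the factor $8\pi$, this is the energy density of the boundary stress tensor \cite{BK}. For a function $N$ on the conformal boundary we write
\[ E(N)=\frac1{8\pi}\int N\mu . \]
The total energy and momentum correspond to $N=1$ and $N=\tilde x^i$.

Positivity of the total energy is proved in \cite{Wang,CH,CMT}, and quasi-local versions are given in \cite{WY,ST}. For conformal boundaries of positive genus, lower bounds under topological hypotheses are due to Lee and Neves \cite{LN} and to Brendle and Hung \cite{BH}. Chru\'sciel and Wutte \cite{CW} treat static conformal boundaries with the weights $N$ that come from twistor spinors. The shielding theorems \cite{LUY,Tsang} remove hypotheses far inside the manifold. Each of these results involves a whole closed surface or a whole end.

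Our main result, Theorem \ref{main}, concerns a single disc. Choose the metric on the conformal boundary to be Euclidean near a disc of radius $\ell$, which is always possible locally. If the scalar curvature satisfies $R\ge-6$, then
\begin{equation}\label{headline}
\frac1{8\pi}\int_{|x|\le\ell}\Big(1-\frac{|x|^2}{\ell^2}\Big)^3\mu\,dx\ \ge\ -\frac3\ell .
\end{equation}
More generally, if $N$ is a compactly supported, nonnegative, convex $C^2$ function of $|x|^2$, then
\begin{equation}\label{headline2}
E(N)\ \ge\ -\frac1{16\pi}\int N^{-1/2}\big(\sqrt2\,|\mathring\nabla^2N|\big)^{3/2}dx ,
\end{equation}
where $\mathring\nabla^2$ is the trace-free Hessian. The right hand sides do not depend on the initial data. There is no assumption on the topology or on the rest of infinity. Completeness and $R\ge-6$ are needed only up to a conformal depth $21\ell$ below the disc. The Horowitz--Myers metrics show that \eqref{headline} is optimal apart from the value of the constant.

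Bounds of this kind are called quantum energy inequalities in quantum field theory. They are known for two-dimensional conformal field theories \cite{Fl,FH}, and Levine \cite{Lev} derived that case from causality in $2+1$ dimensional gravity. Spatially averaged inequalities fail for a free field in four dimensions \cite{FHR}. In the intermediate case considered here, an inequality between the energy of a disc and the area of the minimal surface spanning it was proposed in \cite{LLOSV}, but that area depends on the interior. To our knowledge, no bound independent of the interior was known.

The proof studies the least area $A(t)$ spanned by a circle of radius $t$ near infinity. The idea that a second derivative of such an area is controlled by the boundary energy comes from the holographic proof of the quantum null energy condition \cite{KL}. We estimate the second variation with functions of the distance to the boundary, following the two-dimensional argument of Brendle and Hung \cite{BH}. The new point is that this can be done with a free parameter, which multiplies $A(t)$ in the resulting differential inequality. We choose the parameter so that the weight $N$ solves the adjoint equation. The unknown area then drops out.

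By the Hamiltonian constraint, $R\ge-6$ holds on maximal hypersurfaces under the weak energy condition. We do not treat general non-maximal data, nor the de Sitter reference.

The article is organized as follows. Section 2 describes the conformal boundary and defines the local energy. Section 3 contains an inequality for surfaces with boundary. Section 4 locates the least area surfaces, and Section 5 derives the differential inequality for their area. The local lower bound is proved in Section 6. In Section 7, we bound the mass aspect and the quasi-local energy density by the total energy, and we construct counterexamples in higher dimensions.

\section{Geometry of the conformal boundary}

In this section, we fix the class of initial data and define the local energy. The second fundamental form with respect to a unit normal $\nu$ is $\langle D\nu,\cdot\rangle$, so the unit sphere in $\R^3$ has mean curvature $2$.

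Let $\bar M$ be an orientable 3-manifold with boundary, let $\Sigma$ be a union of boundary components, and let $g$ be a metric on $M=\bar M\setminus\Sigma$. Neither $\bar M$ nor $\Sigma$ needs to be compact, and $g$ need not be complete. The remaining boundary $\partial M$, possibly empty, is assumed compact with nonnegative mean curvature for the normal pointing out of $M$. Thus a minimal horizon is allowed.

\begin{definition}\label{ah}
The metric $g$ is asymptotically hyperbolic with conformal boundary $(\Sigma,h)$ if, in a collar of $\Sigma=\{z=0\}$,
\begin{equation}\label{normal}
g=z^{-2}(dz^2+h_z),\qquad h_z=h+z^2h^{(2)}+z^3h^{(3)}+O(z^4),\qquad \tr_hh^{(2)}=-K .
\end{equation}
Here $h_z$ is smooth up to $z=0$ and $K$ is the Gauss curvature of $h$. The mass aspect is $\mu=\frac32\tr_hh^{(3)}$.
\end{definition}

A smoothly conformally compact metric with curvature tending to $-1$ takes the form $z^{-2}(dz^2+h_z)$ for every $h$ in the conformal class of its boundary \cite{GL}. The conditions on $h_z$ in \eqref{normal} amount to $|Ric+2g|=O(z^2)$ and $R+6=O(z^3)$. Hence they do not depend on the choice of $h$.

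\begin{lemma}\label{aspect}
Let $\omega$ be a smooth function on $\bar M$. Let $\sigma$, $K_\sigma$, $\II$ and $H$ be the induced metric, Gauss curvature, second fundamental form and mean curvature of a level set of $e^\omega z$, with normal $\nu$ pointing to infinity. Then, locally uniformly on $\Sigma$,
\[ |\II-\sigma|=O(z^2),\qquad 2+K_\sigma-H=z^3\mu+O(z^4). \]
In particular, the mass aspect with respect to $e^{2\omega}h$ is $e^{-3\omega}\mu$.
\end{lemma}

\begin{proof}
For $\omega=0$ we have $\II=\sigma-\frac1{2z}\partial_zh_z$ and $K_\sigma=z^2K+O(z^4)$, and the claims follow from \eqref{normal}.

In general, the level set has slope $O(z)$ and second fundamental form $O(z)$ in the metric $z^2g$. This gives $|\II-\sigma|=O(z^2)$. Set $\mathcal G=g-Ric+\frac12Rg$, so that $|\mathcal G|=O(z^2)$. The Gauss equation reads
\[ 2+K_\sigma-H=\mathcal G(\nu,\nu)+\det(\II-\sigma). \]
Let $\nu_0=-z\partial_z$. By the Codazzi equation for the level sets of $z$, $\mathcal G(\nu_0,e)=O(z^3)$ for unit vectors $e\perp\nu_0$. Since $|\nu-\nu_0|=O(z)$, we obtain $\mathcal G(\nu,\nu)=\mathcal G(\nu_0,\nu_0)+O(z^4)$. This reduces the claim to the case $\omega=0$.
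\end{proof}

By Lemma \ref{aspect}, $\mu$ agrees with the mass aspect of \cite{CWY} when $h$ is round.

\begin{definition}
The local energy with respect to a compactly supported continuous function $N$ on $\Sigma$ is
\[ E(N)=\frac1{8\pi}\int_\Sigma N\mu\,dA_h . \]
\end{definition}

It is unchanged when $(h,N)$ is replaced by $(e^{2\omega}h,e^\omega N)$.

A closed disc $B\subset\Sigma$ is called a flat disc of radius $\ell$ if it is the disc $\{|x|\le\ell\}$ in a chart $\{|x|<\ell'\}$, $\ell'>\ell$, in which $h=dx^2$. By the existence of isothermal coordinates, every point is the center of a flat disc for a suitable $h$.

\begin{definition}\label{protected}
For $Z>0$, let $\mathcal U(B,Z)$ be the union, over all small $\eps>0$, of the sets
\[ \{y\in M:\ \operatorname{dist}_g(y,\{\eps\}\times B)<\log(Z/\eps)\}. \]
A flat disc $B$ of radius $\ell$ is protected if $\mathcal U(B,21\ell)$ has compact closure in $\bar M$ and $R\ge-6$ on $\mathcal U(B,21\ell)$.
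\end{definition}

These sets increase as $\eps$ decreases. In the upper half-space, $\mathcal U(B,Z)$ is the union of the horoballs of Euclidean diameter $Z$ based at points of $B$.

\begin{lemma}\label{complete}
If $(M,g)$ is complete and $R\ge-6$, then every flat disc is protected.
\end{lemma}

\begin{proof}
Let $Z=21\ell$, and let $B'$ be a concentric flat disc of radius $\ell+\delta$. Choose $z_1<\delta^2/(4Z)$ so small that $g\ge z^{-2}(dz^2+\frac14dx^2)$ on $(0,z_1]\times B'$. The latter metric is hyperbolic. Hence a curve from $\{\eps\}\times B$ that first leaves this box through its side has length at least $\log\frac{\delta^2}{4\eps z_1}>\log\frac Z\eps$. A curve that reaches the top has used length at least $\log(z_1/\eps)$. So $\mathcal U(B,Z)$ lies in the union of the box and a bounded neighborhood of $\{z_1\}\times B'$.
\end{proof}

\section{An inequality for surfaces with boundary}

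Let $S$ be a compact, connected, orientable Riemannian surface with connected boundary of length $L$. Let $K_S$ be its Gauss curvature, $\kappa$ the geodesic curvature of $\partial S$, and $d$ the distance to $\partial S$. Set $D=\max d$. In this section, we construct test functions for the quadratic form
\[ Q(\phi)=\int_S\big[|\nabla\phi|^2+(K_S+3)\phi^2\big]+\int_{\partial S}\kappa\,\phi^2 . \]

We use the following result on parallel curves, due to Fiala, Hartman \cite{Ha}, and Shiohama and Tanaka \cite[Chapter 4]{SST}; see \cite[Section 2]{BH} for this form. The length $L(s)$ of $\{d=s\}$ agrees almost everywhere on $(0,D)$ with a function of bounded variation. It satisfies $L(0+)=L$ and, as an inequality between measures,
\begin{equation}\label{hartman}
dL\le-G(s)\,ds,\qquad G(s)=\int_{\partial S}\kappa+\int_{\{d\le s\}}K_S .
\end{equation}
The Euler characteristic term has been dropped here. It is nonpositive because $\{d\le s\}$ is connected and has at least two boundary components.

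\begin{proposition}\label{twod}
Let $0<a\le\frac12$. There are numbers $x\in[0,1)$ and $m$, and a nonincreasing function $\Phi:[0,D]\to[0,1]$ with $\Phi(0)=1$ and $\Phi(d)\in H^1(S)$, with the following properties.
\begin{enumerate}
\item[(i)] Either $x>0$ and $m=x^3-a^2x$, or $x=0$ and $m=-a^3/2$.
\item[(ii)] $Q(\Phi(d))\le a^2|S|+2L\sqrt{1-a^2-m}+2\pi x^2$.
\item[(iii)] The support of $\Phi(d)$ lies in $\{d\le\log(20/a)\}$.
\item[(iv)] If $D>1$, then $\Phi$ is smooth on $[0,1]$, and there $|\Phi'+\Phi|+|\Phi''-\Phi|\le C(a^2+x^3)$ with a universal constant $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P(y)=y^2-a^2-m/y$. We solve $\Phi'=-\sqrt{P(\Phi)}$ with $\Phi(0)=1$. Then
\begin{equation}\label{ode}
\Phi''=\Phi+\frac m{2\Phi^2},\qquad (\Phi')^2+3\Phi^2-(\Phi^2)''=a^2 .
\end{equation}

First take $m=-a^3/2$. Then $P(as)=a^2(s^2-1+\frac1{2s})\ge0.19\,a^2$ for all $s>0$. So $\Phi$ reaches zero at
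\[ D_*=\int_0^{1/a}\frac{ds}{\sqrt{s^2-1+\frac1{2s}}}\le2.3+\log\frac2a<\log\frac{20}a , \]
and it vanishes there like $(D_*-s)^{2/3}$. If $D\ge D_*$, we use this function, extended by zero, and set $x=0$.

If $D<D_*$, take $m=x^3-a^2x$ with $a/\sqrt3<x<1$. Then
\[ yP(y)=(y-x)(y^2+xy+x^2-a^2). \]
So $\Phi$ reaches $x$, with vanishing derivative, at $\int_x^1P^{-1/2}dy$. This number is continuous in $x$. It tends to $0$ as $x\to1$ and to $\infty$ as $x\to a/\sqrt3$. We choose $x$ so that it equals $D$. This gives (i) and (iii).

In both cases $f=\Phi^2$ is $C^1$, with $f''$ integrable, $f'\le0$, $f'(D)=0$ and $f(D)=x^2$. By the Gauss--Bonnet theorem, $G(D)\le2\pi$. Integrating by parts and using \eqref{hartman}, we obtain
\[
\begin{split}
\int_SK_Sf(d)+\int_{\partial S}\kappa&=f(D)G(D)-\int_0^Df'G\,ds\le2\pi x^2+\int_0^Df'\,dL\\
&=2\pi x^2-f'(0)L-\int_0^Df''L(s)\,ds .
\end{split}
\]
We have $-f'(0)=2\sqrt{1-a^2-m}$. Hence (ii) follows from the coarea formula and \eqref{ode}.

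For (iv), note that $P(\Phi)\le\Phi^2$ always holds when $x>0$, and holds as long as $\Phi\ge a/2$ when $x=0$. Since $a/2<e^{-1}$, it follows that $\Phi\ge e^{-1}$ on $[0,1]$. The estimates now follow from $(\Phi')^2=P(\Phi)$, from \eqref{ode}, and from $|m|\le a^2+x^3$.
\end{proof}

\section{Geometry of least area surfaces spanning circles}

In this section and the next, $B$ is a protected flat disc with center $p$ and radius $\ell$. We solve the Plateau problem for circles about $p$ and describe the solutions near their boundary.

We may assume that $\bar M$ is compact. Indeed, choose a smooth compact domain in $\bar M$ that contains a neighborhood of $\partial M$ and of the closure of $\mathcal U=\mathcal U(B,21\ell)$. With a partition of unity, change $g$ away from these sets so that it has the form \eqref{normal} along all of the boundary of the domain other than $\partial M$. This changes neither $\mathcal U$ nor $\mu$ near $B$. The scalar curvature outside $\mathcal U$ will play no role.

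Extend $z$ to a smooth positive function on $M$, and let $\eps>0$ be small. Constants $C$, and those implied by $O(\cdot)$, may depend on $g$. They do not depend on $\eps$, on the parameters $t$ and $\lambda$ below, or on the choice of a minimizer.

Set $M_\eps=\{z\ge\eps\}$ and $\Sigma_\eps=\{z=\eps\}$, with induced metric $\sigma=\eps^{-2}h_\eps$. For $y\in\Sigma$, let $\rho_y$ be the $h_\eps$-distance from $y$, regarded as a function on the collar. Let $\rho=\rho_p$. For $0<t\le\ell/\eps$, let $D_t\subset\Sigma_\eps$ be the disc $\{\rho<\eps t\}$ and let $\gamma_t=\partial D_t$. This is a geodesic circle of radius $t$ for $\sigma$. We write
\[ q=\sqrt{1+t^2},\qquad \tau=\eps t,\qquad \bar\tau=\eps q , \]
and we often use $\eps q\le C$. Since $h$ is flat near $B$, we have $K_\sigma=O(\eps^4)$ there. By the Jacobi equation and Lemma \ref{aspect}, the length $L$ and the geodesic curvature $\kappa_\gamma$ of $\gamma_t$ in $\Sigma_\eps$, and the second fundamental form of $\Sigma_\eps$ near $B$, satisfy
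\begin{gather}
\label{circle} L=2\pi t+O(\eps^4t^3),\qquad \kappa_\gamma=t^{-1}+O(\eps^4t),\\
\label{slice} \II=\sigma+O(\eps^2),\qquad 2-H=\eps^3\mu+O(\eps^4).
\end{gather}

Let $A(t)$ be the minimum, over sets $W\subset M_\eps$ of finite perimeter, of
\[ \operatorname{Per}(W;\operatorname{int}M_\eps)+\int_{\partial M_\eps}|1_W-1_{D_t}| . \]
This is the least area of a surface in $M_\eps$ with boundary $\gamma_t$ that is homologous to $D_t$. Clearly $A$ is Lipschitz and $A(0+)=0$.

Fix a minimizer $W$, and let $S$ be the corresponding surface. The projection of $M$ to $M_\eps$ along $\partial_z$ does not increase area, so $S$ is also minimizing in $M$. By the strong maximum principle \cite{SW}, $S$ meets $\Sigma_\eps$ only in $\gamma_t$, and meets $\partial M$ only in whole minimal components. By interior and boundary regularity \cite{HS,St}, $S$ is a smooth compact embedded minimal surface with boundary $\gamma_t$. By the Hopf lemma, it is transverse to $\Sigma_\eps$.

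Let $S_0$ be the component containing $\gamma_t$. The other components are closed. They avoid a fixed collar of $\Sigma$, because the level sets of $z$ are strictly mean convex there.

We locate $S$ with ellipsoids as barriers.

\begin{lemma}\label{barrier}
There are $\varrho_0>0$ and $C_1$, with $C_1\varrho_0^2\le\frac12$, such that the following holds. Let $y\in\Sigma$, $\eps\le\varrho\le\varrho_0$, $\frac12\le c\le2$, and
\[ u_{y,c}=\rho_y^2+c(z^2-\eps^2). \]
At points where $u_{y,c}\le\varrho^2$, the restriction of $u_{y,c}$ to $S$ has no interior local minimum if $c\ge1+C_1\varrho^2$, and no interior local maximum if $c\le1-C_1\varrho^2$.
\end{lemma}

\begin{proof}
Let $u=u_{y,c}$ and $w=(\rho_y^2+c^2z^2)^{1/2}$. Where $u\le\varrho^2$, we have $\rho_y,z\le2\varrho$. In the metric $\tilde g=z^2g$ this gives
\[ \tilde\nabla^2u=2(h_\eps+c\,dz^2)+O(\varrho^2),\qquad|\tilde\nabla u|=2w(1+O(\varrho^2)). \]
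If $\tilde n$ and $\tilde H$ are the normal and the mean curvature of a level set of $u$ for $\tilde g$, its mean curvature for $g$ is
\[ z\tilde H-2\,dz(\tilde n)=\frac zw\Big[(1-c)\Big(1+\frac{c^2z^2}{w^2}\Big)+O(\varrho^2)\Big]. \]
At an interior critical point of $u|_S$, this equals $\Delta_Su/|\nabla u|$, since $S$ is minimal. The lemma follows.
\end{proof}

Along $\gamma_t$, let $T$ be the unit tangent, $n$ the outward normal of $D_t$ in $\Sigma_\eps$, and $\nu$ the outward normal of $M_\eps$. Define $\theta\in(0,\pi)$ by writing the outward conormal $\eta$ and the unit normal $\xi$ of $S_0$ as
\[ \eta=\cos\theta\,n+\sin\theta\,\nu,\qquad\xi=\sin\theta\,n-\cos\theta\,\nu . \]
Let $\kappa$ be the geodesic curvature of $\gamma_t$ in $S_0$, and $\II_S$ the second fundamental form of $S_0$. From $D_TT=-\kappa_\gamma n-\II(T,T)\nu$, we derive
\begin{equation}\label{frame}
\kappa=\kappa_\gamma\cos\theta+\II(T,T)\sin\theta,\qquad\II_S(T,T)=\kappa_\gamma\sin\theta-\II(T,T)\cos\theta .
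\end{equation}

\begin{proposition}\label{trap}
For $0<t\le\ell/\eps$, we have
\begin{equation}\label{shell}
|\rho^2+z^2-\bar\tau^2|\le C\bar\tau^2(z^2-\eps^2)\qquad\text{on }S\cap\{z\le100\eps\}.
\end{equation}
Along $\gamma_t$,
\begin{equation}\label{angle}
\cos\theta=\frac1q+O(\eps^2q),\qquad\sin\theta=\frac tq+O(\eps^2).
\end{equation}
\end{proposition}

\begin{proof}
Let $y\in\Sigma$ and $\varrho\le\min\{\varrho_0,|\rho(y)-\tau|\}$. Then $u_{y,2}\ge\varrho^2$ on $\gamma_t$. By Lemma \ref{barrier},
\begin{equation}\label{cap}
u_{y,2}\ge\varrho^2\quad\text{on }S .
\end{equation}
Evaluating at points of $S$ above $y$, we find
\begin{equation}\label{cone}
|\rho-\tau|\le2z\quad\text{on }S\cap\{z<\varrho_0/2\}.
\end{equation}
A point with $z<\varrho_0/2$ and $|\rho-\tau|>2z$ is joined to $\Sigma_\eps$ by a vertical segment that misses $S$. So $W$ agrees with $\{\rho<\tau\}$ at such points.

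Suppose first that $\bar\tau\le\tau_0$, where $\tau_0$ is a small constant fixed below. Comparing $W$ with $W\cap\{z<2\bar\tau\}$ gives
\[ |S\cap\{z>2\bar\tau\}|\le|\{z=2\bar\tau,\ \rho\le5\bar\tau\}|\le25 . \]
The collar has bounded geometry. By the monotonicity formula, each unit ball in it that is centered on $S$ and misses $\gamma_t$ contains a definite amount of the area of $S$. Since $S_0$ is connected and $\log z$ is $1$-Lipschitz in the collar, there is a constant $\Lambda\ge2$ such that $z\le\Lambda\bar\tau$ on $S_0$, provided $8\Lambda\tau_0\le\varrho_0$. We fix such a $\tau_0$.

By \eqref{cone}, $\rho\le3\Lambda\bar\tau$ on $S_0$. So Lemma \ref{barrier} applies on all of $S_0$, with $y=p$, $\varrho=4\Lambda\bar\tau$ and $c_\pm=1\pm C_1\varrho^2$. Both functions $u_{p,c_\pm}$ equal $\tau^2$ on $\gamma_t$. Hence $u_{p,c_-}\le\tau^2\le u_{p,c_+}$ on $S_0$, which is \eqref{shell}.

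Suppose next that $\bar\tau>\tau_0$. Let $\varrho=\min\{\varrho_0,\frac{\tau_0}2,\frac{\ell'-\ell}2\}$, where $\ell'$ is the radius of the flat chart. Take a point of $S$ with $z\le100\eps$, and let $\delta=|\rho-\tau|\le200\eps$ there. Choose $y$ on the radial geodesic through its projection to $\Sigma$, on the same side of $\gamma_t$, with $|\rho(y)-\tau|=\varrho$. Then \eqref{cap} gives $(\varrho-\delta)^2+2(z^2-\eps^2)\ge\varrho^2$. Hence $\varrho\delta\le2(z^2-\eps^2)$, and \eqref{shell} holds again.

Both sides of \eqref{shell} vanish on $\gamma_t$. Differentiating along $-\eta$ shows that $c=t\cot\theta$ satisfies $|c-1|\le C\eps^2q^2$. In particular, $c$ is bounded, and it is close to $1$ when $t\le1$. Since $\cos\theta=c/\sqrt{c^2+t^2}$ and $\sin\theta=t/\sqrt{c^2+t^2}$, \eqref{angle} follows from the mean value theorem.
\end{proof}

\begin{proposition}\label{collar}
Let $3\le t\le\ell/\eps$, and let $d$ be the distance to $\gamma_t$ in $S_0$. Then $\max d>1$, and the normal exponential map of $\gamma_t$ is a diffeomorphism onto $\{d\le1\}$. On this set,
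\[ K_S=-1+O(t^{-2}),\qquad\Delta d=-1+O(t^{-2}). \]
Along $\gamma_t$, we have $\kappa=1+O(t^{-2})$ and $T(\sin\theta)=O(\eps^2)$.
\end{proposition}

\begin{proof}
Let $X$ be the normal coordinates of $\sigma$ at $p$, and let $Z=z/\eps$. For $\frac12\le Z\le100$, the metric $g$ differs from the hyperbolic metric $Z^{-2}(dZ^2+dX^2)$ by $O(\eps^2)$ in every $C^k$ norm. The hemisphere
\[ S^*=\{|X|^2+Z^2=q^2,\ Z\ge1\} \]
is totally geodesic for the hyperbolic metric and has boundary $\gamma_t$. It is a hyperbolic disc of radius $s_0$, where $\sinh s_0=t$, so $s_0>1.8$.

By \eqref{shell}, $S\cap\{Z\le100\}$ lies within distance $C\eps^2q\le C\eps$ of $S^*$. Outside this neighborhood, $W$ agrees with the region under $S^*$. Use that region as a competitor inside a ball of radius at most $\frac12$ centered on $S^*\cap\{Z\le60\}$. We find that the area of $S$ in the ball exceeds that of $S^*$ by at most $O(\eps)$.

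Allard's interior and boundary regularity theorems \cite{Al1,Al2} therefore apply. They show that $S$ is a normal graph over $S^*\cap\{Z\le50\}$, of a function $v$ that has small $C^{1,\alpha}$ norm and vanishes on $\gamma_t$. Schauder estimates for the minimal surface equation then give, for $Z\le20$,
\[ \|v\|_{C^3}\le C(\|v\|_{C^0}+\eps^2)\le C\eps^2q . \]
This proves the assertions about $d$ and the exponential map. It also gives $|\II_S|\le C\eps^2q$, so $K_S=-1+O(\eps^2)$ by the Gauss equation.

From \eqref{circle}, \eqref{slice}, \eqref{frame} and \eqref{angle}, we get $\kappa=q/t+O(\eps^2)=\coth s_0+O(\eps^2)$. The Riccati equation along the normal geodesics yields
\[ -\Delta d=\coth(s_0-d)+O(\eps^2)=1+O(t^{-2}). \]
Finally, differentiating $\cos\theta=-\langle\xi,\nu\rangle$ gives $T\theta=\II_S(T,\eta)+\II(T,n)=O(\eps^2q)$. Since $\cos\theta=O(1/q)$, we have $T(\sin\theta)=O(\eps^2)$.
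\end{proof}

\section{First and second variation of the least area}

In this section, we derive a family of differential inequalities for $A(t)$. An upper support function at $t$ is a smooth function $\bar A\ge A$, defined near $t$, with $\bar A(t)=A(t)$. The form $Q$ of Section 3 is taken on $S_0$. The boundary computation in the next lemma is familiar from capillary surfaces; see \cite{Li}.

\begin{lemma}\label{variation}
At each $t\in(0,\ell/\eps)$ there is an upper support function with $\bar A'(t)=\int_{\gamma_t}\cos\theta$. Suppose that $\phi\in H^1(S_0)$ is smooth near $\gamma_t$, that $\phi=\sin\theta$ on $\gamma_t$, and that $R\ge-6$ on the support of $\phi$. Then for each $\delta>0$ we can choose $\bar A$ so that, in addition,
\[ \bar A''(t)\le Q(\phi)+\int_{\gamma_t}(\kappa_\gamma\cos\theta-H\sin\theta)+\delta . \]
\end{lemma}

\begin{proof}
First let $\phi$ be any smooth function on $S_0$ with boundary value $\sin\theta$. By transversality, there is a vector field $Y$ on $M_\eps$, supported near $S_0$ and tangent to $\Sigma_\eps$, such that $Y=n$ on the circles near $\gamma_t$ and $\langle Y,\xi\rangle=\phi$ on $S_0$. Its flow for time $s$ takes $D_t$ to $D_{t+s}$. Let $\bar A(t+s)$ be the area of the image of $S$. This is an upper support function, and
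\[ \bar A'=\int H_S\langle Y,\xi\rangle+\int_\gamma\cos\theta , \]
where $H_S$ is the mean curvature of the image. At $s=0$ this proves the first assertion. Differentiating again,
\[ \bar A''(t)=-\int_{S_0}\phi\big[\Delta\phi+(Ric(\xi,\xi)+|\II_S|^2)\phi\big]+\int_{\gamma_t}\Big(\kappa_\gamma\cos\theta+\frac d{ds}\cos\theta\Big). \]

Along $\gamma_t$ we have $D_s\xi=-\nabla\phi+\cos\theta\,D_\eta\xi$ and $D_s\nu=D_n\nu$. Using $\cos\theta=-\langle\xi,\nu\rangle$, then $\II_S(\eta,\eta)=-\II_S(T,T)$ and \eqref{frame}, we compute
\[
\frac d{ds}\cos\theta=\sin\theta\,\big[\partial_\eta\phi-\cos\theta\,\II_S(\eta,\eta)-\II(n,n)\big]=\phi\,\partial_\eta\phi+\kappa\phi^2-H\sin\theta .
\]
The Gauss equation gives $-Ric(\xi,\xi)-|\II_S|^2=K_S-\frac12R-\frac12|\II_S|^2$. As a result,
\[ \bar A''(t)=Q(\phi)-\frac12\int_{S_0}(R+6+|\II_S|^2)\phi^2+\int_{\gamma_t}(\kappa_\gamma\cos\theta-H\sin\theta). \]
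The right hand side is continuous in $\phi\in H^1$, so the lemma follows by approximation.
\end{proof}

The area of the hemisphere $S^*$ in hyperbolic space is $2\pi(q-1)$. We set
\[ F(t)=A(t)-2\pi(q-1). \]
At points of differentiability, $A'=\int_{\gamma_t}\cos\theta$. By \eqref{circle}, \eqref{angle} and $F(0+)=0$,
\begin{equation}\label{crude}
|F'|\le C\eps^2q^2,\qquad|F|\le C\eps^2q^3 .
\end{equation}
These bounds depend on $g$ and are used only in error terms.

\begin{theorem}\label{diffineq}
The function $F$ is semiconcave on $(3,\ell/\eps)$. At almost every $t$ in this interval, and for every $\lambda\in[0,\frac1{10}]$,
\begin{equation}\label{key}
F''+\frac{F'}t-\Big(\frac1{t^2}+\lambda\Big)F\le\int_{\gamma_t}(2-H)+\pi t\lambda^{3/2}+C\eps^2\Big(\frac1t+t\lambda\Big).
\end{equation}
\end{theorem}

\begin{proof}
Fix $t$ and $\lambda$. Set
\[ a^2=q^{-2}+\lambda\le\tfrac15,\qquad b=\frac tq,\qquad\beta=\sin\theta-b . \]
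Let $x$, $m$ and $\Phi=\Phi(d)$ be given by Proposition \ref{twod} for $S_0$. The errors will be measured by
\[ \mathcal R=\eps^2t\,(a^2+x^3). \]
Note that $\eps^2\le Ct^{-2}\le Ca^2$. Hence $\eps^4t$ and $\eps^2/t$ are both $O(\mathcal R)$.

Extend $\beta$ to be constant along the normal geodesics in $S_0$. Let $\psi=\beta\zeta(d)$, where $\zeta$ is a fixed smooth function supported in $[0,1)$ with $\zeta(0)=1$. We take
\[ \phi=b\,\Phi+\psi . \]
It equals $\sin\theta$ on $\gamma_t$, and it is supported within distance $\log(20q)$ of $\gamma_t$. The curve $\gamma_t$ lies within distance $O(\eps)$ of $\{\eps\}\times B$, and $\eps q\le\ell+\eps$. So the support lies in $\mathcal U(B,21\ell)$, where $R\ge-6$. Let $\bar A$ be given by Lemma \ref{variation} with $\delta=\eps^2/t$, and let $\bar F=\bar A-2\pi(q-1)$.

We first compute $Q(\phi)$. By \eqref{angle} and Proposition \ref{collar}, $|\psi|+|\nabla\psi|\le C\eps^2$, and the support of $\psi$ has area $O(t)$. So $Q(\psi)=O(\mathcal R)$. The associated bilinear form satisfies
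\[ Q(\Phi,\psi)=\int_{S_0}\psi\,\big[-\Phi''-\Phi'\Delta d+(K_S+3)\Phi\big]+\int_{\gamma_t}\beta\,\big[\kappa-\Phi'(0)\big]. \]
By Propositions \ref{twod}(iv) and \ref{collar}, the first bracket is $O(a^2+x^3)$ and the second is $2+O(a^2+x^3)$. Since $b=1+O(a^2)$,
\[ Q(\phi)=b^2Q(\Phi)+4\int_{\gamma_t}\beta+O(\mathcal R). \]

Next, \eqref{circle}, \eqref{slice} and \eqref{angle} give
\[ \int_{\gamma_t}(\kappa_\gamma\cos\theta-H\sin\theta)=\frac{2\pi}q+\frac{\bar F'}t-2bL-2\int_{\gamma_t}\beta+\int_{\gamma_t}(2-H)+O(\mathcal R). \]
The function $\sqrt{1-c^2}$ is concave, with value $b$ and slope $-1/t$ at $c=1/q$. Therefore
\[ 2\int_{\gamma_t}\beta\le-\frac2t\int_{\gamma_t}\Big(\cos\theta-\frac1q\Big)=-\frac{2\bar F'}t+O(\mathcal R). \]
Combining the last three displays with Lemma \ref{variation}, we arrive at
\begin{equation}\label{step}
\bar A''+\frac{\bar F'}t\le b^2Q(\Phi)-2bL+\frac{2\pi}q+\int_{\gamma_t}(2-H)+O(\mathcal R).
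\end{equation}

We now apply Proposition \ref{twod}(ii). We have $|S_0|\le A=F+2\pi(q-1)$. Since $b^2=1-q^{-2}$,
\[ 2b\sqrt{1-a^2-m}-2\le-(q^{-2}+a^2+m). \]
After this estimate, replacing $L$ by $2\pi t=2\pi bq$ costs $O(\eps^4t^3(a^2+x^3))=O(\mathcal R)$. Thus
\[ b^2Q(\Phi)-2bL\le b^2a^2F+2\pi b^2\,\mathcal C-\frac{2\pi b^2}q+O(\mathcal R),\qquad\mathcal C=x^2-a^2-qm . \]
The remaining constant terms add up to $2\pi(1-b^2)/q=2\pi/q^3$, which is the second derivative of $2\pi(q-1)$. Moreover, $b^2a^2=t^{-2}+\lambda+O(a^2t^{-2})$, and $a^2t^{-2}F=O(\mathcal R)$ by \eqref{crude}. So \eqref{step} becomes
\begin{equation}\label{step2}
\bar F''+\frac{\bar F'}t-\Big(\frac1{t^2}+\lambda\Big)F\le\int_{\gamma_t}(2-H)+2\pi b^2\,\mathcal C+C\mathcal R .
\end{equation}

We claim that $\mathcal C\le\frac12q\lambda^{3/2}$. If $x=0$, then $\mathcal C=\frac12qa^3-a^2$, and the claim follows from
\[ a^3-\lambda^{3/2}\le\tfrac32aq^{-2}\le\tfrac32a^2/q. \]
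If $x>0$, set $y=x-1/q$. Then
\[ \mathcal C=(qx-1)(a^2-x^2)=q\big[\lambda y-y^2(x+1/q)\big]. \]
This is nonpositive for $y\le0$. For $y>0$ it is at most $q(\lambda y-y^3)\le\frac2{3\sqrt3}q\lambda^{3/2}$. The claim follows, and so $2\pi b^2\mathcal C\le\pi t\lambda^{3/2}$.

It remains to remove $x^3$ from $\mathcal R$. If $x\le2a$, then $x^3\le8a^2$. If $x>2a$, then $\mathcal C\le-\frac38qx^3$, and $2\pi b^2\mathcal C$ absorbs $C\eps^2tx^3$ for small $\eps$. In both cases \eqref{step2} gives \eqref{key} for $\bar F$ at $t$.

In particular, $F$ has upper support functions with a uniform upper bound on their second derivatives, so it is semiconcave. At almost every point it is twice differentiable, and there $F'=\bar F'$ and $F''\le\bar F''$.
\end{proof}

\section{Lower bound of the local energy}

We are ready to prove the main theorem. Let $k\in C^2([0,\infty))$ be nonnegative and convex, with $k=0$ on $[\ell^2,\infty)$. Then $k$ is nonincreasing, and $k''=0$ where $k=0$. For $N(x)=k(|x|^2)$ we have $\sqrt2\,|\mathring\nabla^2N|=4|x|^2k''(|x|^2)$. We set
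\[ \mathcal I(N)=\int_{\{N>0\}}N^{-1/2}\big(\sqrt2\,|\mathring\nabla^2N|\big)^{3/2}dx . \]

\begin{theorem}\label{main}
Let $(M,g)$ be asymptotically hyperbolic, and let $B=\{|x|\le\ell\}$ be a protected flat disc in its conformal boundary. Then for every $N$ as above,
\[ E(N)\ge-\frac1{16\pi}\,\mathcal I(N). \]
In particular, \eqref{headline} holds. If $(M,g)$ is complete and $R\ge-6$, this applies to every flat disc.
\end{theorem}

\begin{proof}
We may assume that $k(0)>0$ and $\mathcal I(N)<\infty$. Let $\lambda_0(\tau)=4\tau^2k''(\tau^2)/k(\tau^2)$ where $k(\tau^2)>0$, and let $\lambda_0=0$ elsewhere. Then
\[ \mathcal I(N)=2\pi\int_0^\ell k(\tau^2)\lambda_0(\tau)^{3/2}\,\tau\,d\tau . \]
The function $\chi(t)=k(\eps^2t^2)$ satisfies
\[ \chi''-\frac{\chi'}t=\eps^2\lambda_0(\eps t)\,\chi . \]
We use \eqref{key} with $\lambda(t)=\min\{\eps^2\lambda_0(\eps t),\frac1{10}\}$, multiply it by $\chi$, and integrate over $(3,\ell/\eps)$.

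On the left hand side, we integrate by parts twice. The singular part of the measure $F''$ is nonpositive. The boundary terms at $\ell/\eps$ vanish, and those at $3$ are $O(\eps^2)$ by \eqref{crude}. So the left hand side is at least
\[ \int\chi\,(\eps^2\lambda_0-\lambda)F\,dt-C\eps^2 . \]
The integrand vanishes unless $\eps^2\lambda_0>\frac1{10}$. There $\eps^2\lambda_0\le C\eps^3\lambda_0^{3/2}$, while $|F|\le C/\eps$. Hence the integral is bounded in absolute value by
\[ C\eps\int_{\{\lambda_0>\eps^{-2}/10\}}k(\tau^2)\lambda_0^{3/2}\,d\tau . \]
This is $o(\eps)$, because $\mathcal I(N)$ is finite and $\lambda_0$ is bounded near $\tau=0$.

On the right hand side, \eqref{slice} and the coarea formula give
\[ \int\chi(t)\int_{\gamma_t}(2-H)\,dt=8\pi\eps\,E(N)+o(\eps). \]
The other two terms satisfy
\[ \pi\int\chi\,t\lambda^{3/2}dt\le\frac\eps2\,\mathcal I(N),\qquad\eps^2\int\chi\Big(\frac1t+t\lambda\Big)dt=O\Big(\eps^2\log\frac1\eps\Big). \]
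Dividing by $\eps$ and letting $\eps\to0$, we obtain $0\le8\pi E(N)+\frac12\mathcal I(N)$. All constants that depend on $g$ have disappeared in the limit.

For $N=(1-|x|^2/\ell^2)_+^3$, the integrand of $\mathcal I(N)$ is $24^{3/2}|x|^3\ell^{-6}$. So $\frac1{16\pi}\mathcal I(N)=\frac{24^{3/2}}{40\ell}<\frac3\ell$. The last assertion is Lemma \ref{complete}.
\end{proof}

\begin{remark}
The Horowitz--Myers metric \cite{HM} whose contractible circle has length $\beta$ at infinity is complete, with $R=-6$ and $\mu=-\frac12(4\pi/3\beta)^3$. Let the other circle be long and let $\beta$ decrease to $2\ell$. The left hand side of \eqref{headline} then tends to $-(2\pi/3)^3/(64\ell)$. So the best constant in \eqref{headline} lies between $0.14$ and $3$.
\end{remark}

\begin{remark}
Theorem \ref{main} can be read as a singularity theorem. If $R\ge-6$ and \eqref{headline} fails, then $g$ is incomplete within conformal depth $21\ell$ of the disc. A depth proportional to $\ell$ is needed. Indeed, the metric $(r^2+\mu_0/r)^{-1}dr^2+r^2dx^2$, with $\mu_0>0$, has $R=-6$ and $\mu=-\mu_0$, and its singularity is at depth $(4/\mu_0)^{1/3}$.
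\end{remark}

Letting $\ell\to\infty$ in \eqref{headline} gives a positive energy theorem for planar boundaries. It requires no uniformity of the expansion \eqref{normal} as $|x|\to\infty$.

\begin{corollary}
Let $(M,g)$ be complete and asymptotically hyperbolic with $R\ge-6$. Suppose a component of $(\Sigma,h)$ is the Euclidean plane, and $\mu$ is integrable on it. Then $\int_{\R^2}\mu\,dx\ge0$.
\end{corollary}

\section{Quasi-local/total energy density}

In the first subsection, we add up local inequalities and bound the mass aspect by the total energy. In the second, we transfer this bound to the quasi-local energy density of a finite surface. In the last, we show that the results are special to three dimensions.

\subsection{The mass aspect is bounded by the total energy}

\begin{theorem}\label{total}
Let $(\Sigma,h)$ be a closed orientable surface and $N$ a smooth positive function on it. There are $\delta>0$ and $C$, depending only on $h$ and $N$, with the following property. Let $(M,g)$ be complete and asymptotically hyperbolic with $R\ge-6$, and let $(\Sigma,h)$ be a component of its conformal boundary. Then $E(N+\psi)\ge-C$ whenever $\|\psi\|_{C^8}\le\delta$. Consequently,
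\[ |E(\psi)|\le\delta^{-1}\|\psi\|_{C^8}\,\big(E(N)+C\big)\qquad\text{for all }\psi\in C^8(\Sigma). \]
\end{theorem}

\begin{proof}
In this proof, constants do not depend on $(M,g)$. Cover $\Sigma$ by finitely many isothermal charts $\{|x|<4\}$ such that the discs $\{|x|<1\}$ still cover. In each chart we use the flat metric, by the conformal invariance of $E$.

Call $k(|x|^2)$ a kernel if $k$ is as in Section 6 with $\ell\le1$ and $\mathcal I<\infty$. By Theorem \ref{main}, for a kernel $k$ and a continuous function $\nu\ge0$ supported in $\{|x|\le2\}$,
\begin{equation}\label{conv}
E(k*\nu)\ge-\frac{\mathcal I(k)}{16\pi}\int\nu .
\end{equation}

A multiple of $|x|^6\log|x|$ is a fundamental solution of $\Delta^4$. Cutting it off, we obtain radial functions $F_1,F_2$ supported in $\{|x|^2\le\frac12\}$ such that
\[ \psi=F_1*\Delta^4\psi+F_2*\psi\qquad\text{for }\psi\in C^8_c(\R^2). \]
Both are $C^2$ functions of $|x|^2$. Let $k_0=C_0(1-|x|^2)_+^3$. For large $C_0$, the four functions $k_0\pm F_j$ are kernels.

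Let $0\le\zeta\le1$ be smooth, supported in $\{|x|\le2\}$, and equal to $1$ on $\{|x|\le\frac32\}$. Set $W=2k_0*\zeta$. Suppose $\psi$ is supported in $\{|x|\le\frac32\}$, and that $\psi_1=\Delta^4\psi$ and $\psi_2=\psi$ are at most $1$ in absolute value. Then
\[ W+\psi=\sum_{j=1}^2\sum_\pm\,(k_0\pm F_j)*\frac{\zeta\pm\psi_j}2 , \]
and \eqref{conv} gives
\begin{equation}\label{bump}
E(W+\psi)\ge-C .
\end{equation}

Let $W_i$ be the smooth weight on $\Sigma$ defined by $W$ in the $i$-th chart. Choose $c>0$ with $N-c\sum W_i>0$. Let $\zeta_i$ be a partition of unity subordinate to the unit discs, and set $N_i=\zeta_i(N-c\sum_jW_j)\ge0$. In the $i$-th chart, let $N_i^s$ be the convolution of $N_i$ with the multiple of $(s^2-|x|^2)_+^3$ that has integral one. Then
\[ N+\psi=\sum_iN_i^s+\sum_i\big[cW_i+(N_i-N_i^s)+\zeta_i\psi\big]. \]
As $s\to0$, $N_i^s\to N_i$ in $C^8$. Fix $s$ and $\delta$ so small that \eqref{bump}, multiplied by $c$, applies to each bracket. The terms $N_i^s$ are covered by \eqref{conv}. This proves the first assertion. The second follows by applying the first to $\pm\delta\psi/\|\psi\|_{C^8}$.
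\end{proof}

\subsection{The quasi-local energy density}

We pass to finite surfaces with the quasi-spherical extension of Bartnik \cite{Ba}, as in \cite{WY,ST}.

\begin{theorem}\label{quasi}
Let $(\Sigma,h)$ and $N$ be as in Theorem \ref{total}. There are $r_0$, $\delta>0$ and $C$, depending only on $h$ and $N$, with the following property. Let $r\ge r_0$. Let $M_0$ be a compact orientable 3-manifold with $R\ge-6$, whose boundary is $(\Sigma,\sigma=r^2h)$ and has mean curvature $H>0$. Then
\[ r\int_\Sigma(N+\psi)(2+K_\sigma-H)\,d\sigma\ge-C\qquad\text{whenever }\|\psi\|_{C^8}\le\delta . \]
\end{theorem}

\begin{proof}
Decrease $\delta$ so that $N+\psi\ge N/2$, and write $N$ for $N+\psi$. Dilating the metric by a factor slightly larger than $1$, we may assume $R>-6$ on $M_0$. Let $\eta(z)\ge0$ be small and smooth, positive near $z=1/r$, and zero for $z\le1/(2r)$.

On $(0,1/r]\times\Sigma$, consider $g_+=z^{-2}(V^{-1}dz^2+h)$. Its level sets have mean curvature $2\sqrt V$. Its scalar curvature is $-6+2\eta$ exactly when
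\begin{equation}\label{qs}
-z\partial_zV=z^2\Big(\frac{\Delta V}{2V}-\frac{3|\nabla V|^2}{4V^2}\Big)+3+z^2K-\eta-3V ,
\end{equation}
with derivatives taken for $h$. We prescribe $2\sqrt V=(1-\eta_1)H$ at $z=1/r$, with $\eta_1>0$ small. The equation is parabolic as $z$ decreases. For large $r_0$ we have $3+z^2K-\eta\ge1$, so the maximum principle keeps $V$ between positive constants. Hence the solution exists for all $z>0$ \cite{LSU}.

For $z\le1/(2r)$, write $V=1+z^2K+z^3w$. Then
\begin{equation}\label{qsw}
-\partial_zw=\frac{\Delta K+z\Delta w}{2V}-\frac{3z^2|\nabla K+z\nabla w|^2}{4V^2},
\end{equation}
and $w$ is bounded by the maximum principle. In the time variable $-z^2/2$, the function $w_1=w+\frac z2\Delta K$ satisfies a uniformly parabolic equation. Its principal part is $\Delta w_1/(2V)$. Its remaining terms are smooth in $z$, the point of $\Sigma$, $w_1$ and $\nabla w_1$, and grow at most quadratically in $\nabla w_1$. The estimates of \cite{LSU} bound all tangential derivatives of $w_1$, and \eqref{qsw} then shows that $w$ is smooth up to $z=0$. So $g_+$ is asymptotically hyperbolic with conformal boundary $(\Sigma,h)$.

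We attach $g_+$ to $M_0$ by \cite[Theorem 5]{BMN}. That theorem concerns two metrics that agree along a boundary, the first having larger mean curvature. It deforms the first, in an arbitrarily small neighborhood, to equal the second near the boundary. The scalar curvature stays above the minimum of the two, less an arbitrarily small number. Both of our metrics have $R>-6$ near the junction. We therefore obtain a smooth complete manifold with $R\ge-6$, to which Theorem \ref{total} applies.

Let
\[ e(z)=z^{-3}\int_\Sigma N\,(2+z^2K-2\sqrt V)\,dA_h . \]
By Lemma \ref{aspect}, $e(0+)=8\pi E(N)\ge-C$. Set $P=z^2(K-\Delta N/N)-\eta$, so that $|P|\le1$ for large $r_0$. From \eqref{qs} and integration by parts,
\[ -ze'(z)=z^{-3}\int N\Big[6+z^2K-3\sqrt V-\frac{3+P}{\sqrt V}\Big]dA_h . \]
We have $3\sqrt V+(3+P)/\sqrt V\ge6\sqrt{1+P/3}\ge6+P-P^2/3$. As a result,
\[ -e'(z)\le z^{-4}\int N\Big(\eta+\frac{P^2}3\Big)dA_h\le C+Cz^{-4}\eta . \]
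Integrate over $(0,1/r]$, and let $\eta$ and $\eta_1$ tend to zero.
\end{proof}

\begin{corollary}
In Theorem \ref{quasi}, suppose that $\Sigma$ is a sphere with spacelike mean curvature vector $\vec H$, and that $M_0$ is a maximal hypersurface in a spacetime satisfying the weak energy condition. For a function $\psi$ on $\Sigma$, set
\[ \mathcal E(\psi)=\frac r{8\pi}\int_\Sigma\psi\,(H_0-|\vec H|)\,d\sigma . \]
Then, with $r_0$, $\delta$ and $C$ depending only on $h$ and $N$,
\[ |\mathcal E(\psi)|\le\delta^{-1}\|\psi\|_{C^8}\,(\mathcal E(N)+C)\qquad\text{for all }r\ge r_0. \]
\end{corollary}

\begin{proof}
For large $r$ we have $K_\sigma>-1$, so the isometric embedding in $\mathbb H^3$ exists by Pogorelov's theorem. The Gauss equation gives $H_0\ge2\sqrt{1+K_\sigma}\ge2+K_\sigma-K_\sigma^2$. Also $|\vec H|\le H$ and $r\int K_\sigma^2\,d\sigma=O(1/r)$. So $\mathcal E(N+\psi)\ge-C$ whenever $\|\psi\|_{C^8}\le\delta$, and the claim follows as in Theorem \ref{total}.
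\end{proof}

\begin{remark}
Take $N=1$ in Theorem \ref{quasi} and rescale. A mean convex fill-in of $(\Sigma,h)$ with $R\ge-6\kappa^2$ and $\kappa\ge r_0$ then satisfies
\[ \int_\Sigma H\le2\kappa|\Sigma|+2\pi\chi(\Sigma)\kappa^{-1}+C\kappa^{-2}. \]
The estimates of \cite{Baer,FHH}, which apply in higher dimensions as well, are linear in $\kappa$, and \cite{Baer} gives the sharp leading term.
\end{remark}

\subsection{Higher dimensions}

Let $b=(1+r^2)^{-1}dr^2+r^2h$ be the hyperbolic metric on $\R^n$, where $h$ is the round metric on $S^{n-1}$. Suppose $g=(1+r^{-n}v+O(r^{-n-1}))\,b$ near infinity. Its mass aspect is $\mu=\frac12(n^2-1)v$, which agrees with Definition \ref{ah} when $n=3$. The next theorem is a gravitational counterpart of \cite{FHR}. It is close in spirit to the deformations of the mass aspect for $n\ge4$ in \cite{CGNP}.

\begin{theorem}
Let $n\ge4$, and suppose $N\in C^\infty(S^{n-1})$ is not the restriction of an affine function. Then $\int N\mu$ is unbounded below among complete metrics on $\R^n$ with $R=-n(n-1)$ that have the above form near infinity. In particular, this holds for every nonzero $N$ that vanishes on an open set.
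\end{theorem}

\begin{proof}
The hypothesis means that $\Theta=\mathring\nabla^2N$ does not vanish identically. Let $V$ be a smooth function on $\R^n$ with
\[ V=rN+\frac1{2r}\Big(N+\frac{\Delta_hN}{n-1}\Big)\qquad\text{for }r\ge1 . \]
Set $\mathcal T=\nabla^2V-(\Delta V)b+(n-1)Vb$. A direct computation gives
\[ |\mathcal T-r\Theta|_b=O(r^{-2}),\qquad\tr_b\mathcal T=O(r^{-3}). \]
The linearized scalar curvature at $b$ satisfies
\begin{equation}\label{lin}
V\,DR(e)=\operatorname{div}\big[V(\operatorname{div}e-d\tr e)-e(\nabla V)+\tr e\,dV\big]+\langle e,\mathcal T\rangle .
\end{equation}

Let $\eta>0$ be small and $\Lambda$ large. Constants below depend on neither. Let $0\le\zeta(r)\le1$ be supported in $[1,2\Lambda]$ and equal to $1$ on $[2,\Lambda]$, with uniformly bounded derivatives in $\log r$. Set $g'=b+\eta\zeta\Theta$.

For $0<p<n$, the function $w_p=(1+r^2)^{-p/2}$ satisfies $(\Delta-n)w_p\le-(p+1)(n-p)w_p$. Let
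\[ w=\min\{w_2,\Lambda^{n-3}w_{n-1}\}. \]
Then $g'-b$ and its derivatives are $O(\eta w)$. For large $C$ and small $\eta$, the functions $1\pm C\eta w$ are therefore a supersolution and a subsolution of the Yamabe equation. We obtain $g=U^{4/(n-2)}g'$ with $R=-n(n-1)$. It has the stated expansion at infinity by \cite{ACF}. By Schauder estimates, $e=g-b$ and its first two derivatives are $O(\eta w)$. Hence $DR(e)=O(\eta^2w^2)$.

Integrate \eqref{lin} over $\R^n$. The flux at infinity is $2\int N\mu$. Let $I=\int_1^\Lambda r^{n-5}dr$, which tends to infinity with $\Lambda$ because $n\ge4$. We have $\int|V|w^2\le CI$ and $\int w|\tr\mathcal T|=o(I)$. Also,
\[ \langle\Theta,\mathcal T\rangle_b=r^{-3}|\Theta|_h^2+O(r^{-4}). \]
It follows that, for some $c>0$,
\[ 2\int_{S^{n-1}}N\mu=\int V\,DR(e)-\int\langle e,\mathcal T\rangle\le\big(C\eta^2-c\eta+o(1)\big)I . \]
Fix $\eta<c/C$ and let $\Lambda\to\infty$.
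\end{proof}

\end{document}
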